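\documentclass[11pt]{amsart}
\usepackage[letterpaper,margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bX}{\mathbb{X}}
\newcommand{\vp}{\varphi}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\ddc}{\mathrm{dd^c}}
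\newcommand{\db}{\bar\partial}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\Psh}{\mathrm{Psh}}
\newcommand{\QM}{\mathrm{QM}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dv}{\mathrm{div}}
\newcommand{\DHM}{\mathrm{DH}}

\begin{document}
\title[Solitons with measure-valued weights]{On the Yau-Tian-Donaldson conjecture for K\"ahler-Ricci solitons with measure-valued weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a log Fano variety with a torus action, twisted by an invariant closed positive klt current. We attach a soliton equation to every probability measure $\nu$ on the moment polytope. The measure may be singular, may have atoms, and may charge the boundary. Smooth positive densities give the twisted $g$-solitons studied by Han and Li. Other choices give moment measures and coupled K\"ahler-Einstein metrics. For every $\nu$ and every twisting current, we prove that a solution exists if and only if a non-uniform valuative polystability condition holds, and that the solution is unique up to automorphisms. For a large class of weights, including all those that charge the interior of the polytope, special degenerations suffice to test the condition.
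\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

K\"ahler-Einstein metrics, K\"ahler-Ricci solitons, Mabuchi solitons and their twisted versions all solve an equation of the form introduced by Berman and Witt Nystr\"om \cite{BW14}:
\begin{equation}\label{eq-g}
g(\mm_\vp)\,(\ddc\vp)^n=e^{-\vp-\psi}.
\end{equation}
Here $\mm_\vp$ is the moment map of a torus action, $g$ is a function on the moment polytope $P$, and $\Theta=\ddc\psi\ge0$ is the twisting current. For smooth $g>0$ and arbitrary klt singularities, Han and Li \cite[Theorem 1.7]{HL23} proved that \eqref{eq-g} is solvable exactly when an equivariant \emph{uniform} Ding stability condition holds. Their proof extends the variational method of \cite{BBJ21,Li22}. For $\Theta=0$, uniform stability was later replaced by polystability (see \cite{BLXZ23} and \cite{Li21}), by means of the finite generation theorem of Liu, Xu and Zhuang \cite{LXZ22}.

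Equation \eqref{eq-g} prescribes the image of $e^{-\vp-\psi}$ under the moment map. Up to a constant this image must be $\nu=g\,\DHM$, where $\DHM$ is the normalized Duistermaat-Heckman measure. On a toric variety this is the whole content of the equation (see \cite{BB13}), and there it makes sense for any measure $\nu$. Cordero-Erausquin and Klartag \cite{CK15} solved it in that generality. Outside the toric case, the results we know of require $\nu$ to have a density.

In this paper we formulate the equation, and prove the Yau-Tian-Donaldson correspondence, for \emph{all} probability measures on $P$ and all klt twisting currents. The stability condition has no uniformity in it. Singular weights give equations of a different kind from \eqref{eq-g}. A finitely supported $\nu$ gives a system of Monge-Amp\`ere equations on GIT quotients of $X$, and the coupled K\"ahler-Einstein system of \cite{HW19} is one instance (see Section \ref{sec-ex}).

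We now fix the notation. Let $X$ be a normal projective variety of dimension $n$, and let $D\geq 0$ be a $\Q$-divisor with $K_X+D$ $\Q$-Cartier. Let $\psi$ be a psh metric on a $\Q$-line bundle $B$, put $\Theta=\ddc\psi$, and suppose that $L=-(K_X+D)-B$ is ample. Each metric $\vp$ on $L$ defines a measure $\mu_\vp=e^{-\vp-\psi}$ on $X$. We assume that $(X,D+\Theta)$ is klt, that is, $\mu_\vp$ is finite for smooth $\vp$. Let $T\cong(S^1)^r$ act effectively and holomorphically on $X$, with a lift to $L$, preserving $D$ and $\psi$. Write $\bX=(X,D+\Theta,T)$. For sufficiently divisible $m$, let $R_m=H^0(X,mL)=\bigoplus_\alpha R_{m,\alpha}$ be the weight decomposition, and put $R=\bigoplus_m R_m$.

For a compact torus $K$ acting on $(X,L)$, set $N_K=\mathrm{Hom}(\C^*,K_\C)\otimes\R$. For $\xi\in N_K$, let $\xi\cdot\vp$ be the pullback of $\vp$ by $\exp(\xi/2)$. Thus $\xi\cdot\log|e|^2=\log|e|^2+\la\alpha,\xi\ra$ if $e$ is a section of weight $\alpha$. Let $\Psh_K$ be the set of $K$-invariant psh metrics on $L$. If $\vp\in\Psh_T$, then $\xi\mapsto(\xi\cdot\vp)(x)$ is convex on $N_T$. Its gradient $\mm_\vp(x)\in P$ at $\xi=0$ exists for almost every $x$. For $y\in P$, the partial Legendre transform
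\begin{equation}\label{eq-red}
\vp^y=\inf_{\xi\in N_T}\big(\xi\cdot\vp-\la y,\xi\ra\big)
\end{equation}
descends to the GIT quotient $\pi_y:X\dashrightarrow Y_y$ at level $y$. Let $\bE_y(\vp)$ and $\MA(\vp^y)$ be its normalized Monge-Amp\`ere energy and measure on $Y_y$. Given a Borel probability measure $\nu$ on $P$, we put
\[
\bE_\nu(\vp)=\int_P\bE_y(\vp)\,d\nu(y),\qquad \bL(\vp)=-\log\mu_\vp(X),\qquad \bD=\bL-\bE_\nu .
\]

\begin{definition}
A metric $\vp\in\Psh_T$ with $\bE_\nu(\vp)>-\infty$ is a \emph{$\nu$-soliton} if
\begin{equation}\label{eq-nu}
(\mm_\vp)_*\mu_\vp=\nu\qquad\text{and}\qquad(\pi_y)_*\mu_{\vp,y}=\MA(\vp^y)\ \text{ for $\nu$-a.e. }y.
\end{equation}
Here $\mu_{\vp,y}$ is the conditional measure of $\mu_\vp$ on $\{\mm_\vp=y\}$.
\end{definition}

When $\nu=g\,\DHM$ with $g$ smooth and positive, the $\nu$-solitons are, up to an additive constant, the finite energy solutions of \eqref{eq-g} (Proposition \ref{prop-g}).

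Let $H$ be the identity component of the group of automorphisms of $X$ that commute with $T$ and preserve $D$ and $\Theta$. Fix a maximal compact torus $K\subset H$. It contains $T$. Put
\[
N_K^\Theta=\{\xi\in N_K:\ \iota_\xi\Theta=0\}.
\]
Let $\QM^K$ be the set of $K$-invariant quasi-monomial valuations, including the trivial one. It contains the valuations $\wt_\xi$, $\xi\in N_K$, which take the value $\la\alpha,\xi\ra$ on rational functions of weight $\alpha$. Let $v\in \QM^K$, and let $y\in P$ be rational. Denote by $S_y(v)$ and $\ell_y(v)$ the limits of $\frac1m$ times the mean and the minimum of the vanishing orders of $R_{m,my}$ along $v$. Irrational $y$ are treated in Section \ref{sec-val}. Set
\[
S_\nu(v)=\int_PS_y(v)\,d\nu(y),\qquad \ell_\nu(v)=\nu\text{-}\operatorname*{ess\,inf}_y\ell_y(v),\qquad \beta(v)=A_\Theta(v)-S_\nu(v),
\]
where $A=A_{X,D}$ is the log discrepancy and $A_\Theta(v)=A(v)-v(\Theta)$.

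\begin{definition}
We call $\bX$ \emph{$\nu$-polystable} if:
\begin{enumerate}
\item[(P1)] $\beta(v)\ge0$ for all $v\in\QM^K$, with equality only if $v=\wt_\xi$ for some $\xi\in N_K^\Theta$;
\item[(P2)] $S_\nu(\wt_\xi)>\ell_\nu(\wt_\xi)$ for all nonzero $\xi\in N_K^\Theta$.
\end{enumerate}
\end{definition}

Condition (P2) only excludes degenerate weights. It is automatic if $\nu$ charges the interior of $P$ and is not supported in a hyperplane (Lemma \ref{lem-big}).

\begin{theorem}\label{thm-A}
For every $\bX$ as above and every probability measure $\nu$ on $P$, the following are equivalent:
\begin{enumerate}
\item[(i)] $\bX$ admits a $\nu$-soliton;
\item[(ii)] $\bD$ is coercive modulo $N_K^\Theta$ (Definition \ref{def-coer});
\item[(iii)] $\bX$ is $\nu$-polystable.
\end{enumerate}
The curvature currents of two $\nu$-solitons are related by the flow of a $T$-invariant holomorphic vector field $V$ with $\iota_V[D]=\iota_V\Theta=0$.
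\end{theorem}

Call a valuation $v$ \emph{special} if $\gr_vR$ is finitely generated and has normal $\mathrm{Proj}$. A special divisorial valuation induces a special test configuration in the sense of \cite[Section 7]{HL23}. Call $\nu$ \emph{big} if it is not concentrated on a proper face of $P$, and $\dim Y_y=n-r$ on a set of positive $\nu$-measure. Every measure that charges the interior of $P$ is big. Finally, say that $\Theta$ has \emph{algebraic singularities} if there are $c\geq0$ and an ideal $\mathfrak b$ with $v(\Theta)=c\,v(\mathfrak b)$ for all divisorial $v$. This covers smooth forms and the currents attached to linear systems.

\begin{theorem}\label{thm-B}
If $\nu$ is big, it suffices to check \textup{(P1)} on special valuations in $\QM^K$. If in addition $\Theta$ has algebraic singularities, it suffices to check it on special divisorial valuations in $\QM^K$.
\end{theorem}

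\begin{remark}
The hypothesis on $\Theta$ in the second statement cannot be dropped (Section \ref{sec-toric}). We have not decided whether bigness can be dropped from Theorem \ref{thm-B}. This concerns only certain measures carried by $\partial P$, and Theorem \ref{thm-A} does apply to them. We always test stability equivariantly for a torus, and do not consider the nonabelian groups allowed in \cite{HL23}. Smoothness of solutions cannot be expected: if $\nu$ has finite support, a $\nu$-soliton is the maximum of finitely many $\vp^y$.
\end{remark}

For general $\nu$ the energy $\bE_\nu$ is not comparable with the usual one. Metrics of finite $\nu$-energy can have positive Lelong numbers, and there is no weighted Monge-Amp\`ere operator on $X$. So the Mabuchi functional and the entropy compactness used in \cite{HL23} are not available. Our main observation is that geodesics, and the rays attached to valuations, commute with \eqref{eq-red} at every single level $y$, including irrational and boundary levels. Statements on the quotients can then be integrated against any measure. The missing compactness is recovered by sampling finitely many levels at random (Lemma \ref{lem-cont}).

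Several ideas are borrowed. Partial Legendre transforms were used in this subject in \cite{BW14}. The analysis of a destabilizing ray through its Legendre transform, using only the Ding functional, is due to Darvas and Zhang \cite{DZ24}. The passage to a quasi-monomial valuation combines an argument from \cite{JM12,BJ20} with Xu's theorem \cite{Xu20}. Section \ref{sec-special} follows the strategy of \cite{LXZ22,BLXZ23}. Necessity and uniqueness rest on the equality case of Berndtsson's convexity theorem \cite{Ber15}. For unbounded weights on manifolds this was recently proved in \cite{LSWZ26}. We need it on klt pairs, and prove it in the Appendix.

Section \ref{sec-fun} constructs the functionals and identifies solitons with minimizers. Section \ref{sec-NA} proves the slope formulas. Theorem \ref{thm-A} is proved in Sections \ref{sec-exist} and \ref{sec-YTD}, and Theorem \ref{thm-B} in Section \ref{sec-special}. Section \ref{sec-ex} contains examples.

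\section{Functionals and the soliton equation}\label{sec-fun}

In Sections \ref{sec-fun}--\ref{sec-exist}, $K$ is any compact torus with $T\subset K\subset H$. It lifts to $L$, because $H^1(X,\mathcal O_X)=0$ (see Section \ref{sec-int}). Fix a $K$-invariant Fubini-Study metric $\vp_0$ such that $\mu_0=\mu_{\vp_0}$ has mass one. A metric $\vp$ is \emph{bounded} if $\vp-\vp_0$ is bounded. A path $\vp(t)$ is a \emph{subgeodesic} if $\vp(\tau+\bar\tau)(x)$ is psh in $(x,\tau)$.

By \emph{openness} we mean the theorem of Guan and Zhou \cite{GZ15}, applied on a resolution (see \cite[Section 2.2]{DZ24}). It says that if quasi-psh functions $u_j$ increase a.e.\ to $u$ and $e^{-u}\in L^1(\mu_0)$, then $e^{-u_j}\in L^1(\mu_0)$ for large $j$. It also implies that a finite measure $\mu_\vp$ has an $L^p$ density on any resolution, for some $p>1$.

\subsection{Reduced metrics}
The closures of the $T_\C$-orbits have finitely many moment polytopes. Fix a rational triangulation of $P$ in which each of them is a subcomplex, and call its relatively open simplices \emph{cells}. The semistable locus at level $y$ depends only on the cell $\sigma\ni y$. Denote it by $X_\sigma$, and let $\pi_\sigma:X_\sigma\to Y_\sigma=Y_y$ be the good quotient. The variety $Y_\sigma$ is normal and projective.

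Let $y_i$ be the vertices of $\sigma$. For a fixed divisible $m$, choose bases $(e_{ij})_j$ of $R_{m,my_i}$ made of $K$-weight vectors. For each $i$, these sections have no common zero on $X_\sigma$, and they generate a line bundle $mL_{y_i}$ on $Y_\sigma$. For $y=\sum t_iy_i\in\sigma$ put
\[
L_y=\sum_it_iL_{y_i},\qquad \chi_y=\sum_i\frac{t_i}m\log\sum_j|e_{ij}|^2 .
\]
Then $L_y$ is ample, and $\chi_y\in\Psh_K$ induces a smooth metric on it with curvature $\theta_y\ge0$. For rational $y$ and divisible $m$ we have $H^0(Y_\sigma,mL_y)=R_{m,my}$.

Call $\chi\in\Psh_T$ \emph{$y$-homogeneous} if $\xi\cdot\chi=\chi+\la y,\xi\ra$ for all $\xi\in N_T$. By Kiselman's minimum principle \cite{Kis78}, $\vp^y$ is the largest $y$-homogeneous psh metric below $\vp$, or is identically $-\infty$.

\begin{lemma}\label{lem-desc}
The map $u\mapsto\chi_y+\pi_\sigma^*u$ is a bijection from $\theta_y$-psh functions on $Y_\sigma$ to $y$-homogeneous psh metrics. Write $\vp^y=\chi_y+\pi_\sigma^*u^y$. If $\vp$ is bounded, then the $u^y$ are uniformly bounded, and $y\mapsto u^y$ is continuous on $\sigma$ in the sup norm.
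\end{lemma}
\begin{proof}
Given $u$, the metric $\chi_y+\pi_\sigma^*u$ is psh on $X_\sigma$ and bounded above, so it extends to the normal variety $X$. Conversely, let $\chi$ be $y$-homogeneous. The function $\chi-\chi_y$ on $X_\sigma$ is $T_\C$-invariant and psh along the fibres of $\pi_\sigma$. A subharmonic function on a disc that is constant off the origin is constant. By the Hilbert-Mumford criterion, $\chi-\chi_y$ is therefore constant on the fibres. Local sections of $\pi_\sigma$ show that it descends to a $\theta_y$-psh function on a Zariski open set. This function is bounded above, since a compact subset of $X_\sigma$ maps onto $Y_\sigma$. So it extends to the required $u$.

If $\vp$ is bounded, then $\chi_y\le\vp+C$ for all $y$, and hence $u^y\ge-C$. The functions $y\mapsto u^y(z)$ are concave on $\sigma$, and at the barycenter they are bounded above uniformly in $z$. They are therefore uniformly bounded and locally equi-Lipschitz.
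\end{proof}

\subsection{The $\nu$-energy}
Let $E$ and $\MA$ be the Monge-Amp\`ere energy and measure of $(Y_\sigma,\theta_y)$, both divided by $\vol(L_y)$. If $Y_\sigma$ is a point, then $E(u)=u$. We use the following facts from \cite{BBGZ13,BBEGZ19}. The energy is increasing, concave and upper semicontinuous, and $E(u+c)=E(u)+c$. It is continuous along decreasing sequences and affine along bounded geodesics. If $E(u)>-\infty$, then $u$ has zero Lelong numbers on every resolution, and
\begin{equation}\label{eq-E}
E(u')-E(u)\le\int(u'-u)\,\MA(u),\qquad \frac d{ds}\Big|_{s=0}E\big(\mathrm{env}(u+sf)\big)=\int f\,\MA(u).
\end{equation}
Here $f$ is continuous and $\mathrm{env}$ is the $\theta_y$-psh envelope.

Define $\bE_y(\vp)=E(u^y)-E(u_0^y)$, where $u_0^y$ comes from $\vp_0$, and $\MA(\vp^y)=\MA(u^y)$. For bounded $\vp$ both are continuous on each cell, by Lemma \ref{lem-desc} and Bedford-Taylor theory. The transform \eqref{eq-red} commutes with decreasing limits. So for general $\vp$ the function $(y,z)\mapsto u^y(z)$ is Borel, $\bE_y(\vp)$ is Borel in $y$, and so is $\MA(\vp^y)$ where the energy is finite. Since $\bE_y(\vp)\le\sup(\vp-\vp_0)$, the integral $\bE_\nu$ is well defined. Put
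\[
\cE^1_{\nu,K}=\{\vp\in\Psh_K:\ \bE_\nu(\vp)>-\infty\}.
\]
The geodesic between two bounded metrics is the upper envelope of the subgeodesics with at most these boundary values. Between $\vp,\vp'\in\cE^1_{\nu,K}$, we take the decreasing limit of the geodesics joining $\max(\vp,\vp_0-j)$ to $\max(\vp',\vp_0-j)$.

\begin{proposition}\label{prop-E}
The functional $\bE_\nu$ is increasing, concave, continuous along decreasing sequences and upper semicontinuous in $L^1$, and $\bE_\nu(\vp+c)=\bE_\nu(\vp)+c$. Along geodesics, $\bE_\nu$ is affine and $\bL$ is convex.
\end{proposition}
\begin{proof}
The map $\vp\mapsto\vp^y$ is increasing and concave, and it commutes with adding constants and with decreasing limits. This gives the first sentence, except for semicontinuity. For that, note that if $\vp_j\to\vp$ in $L^1$, then $(\sup_{j\ge k}\vp_j)^*$ decreases to $\vp$.

For the last sentence it is enough to consider a bounded geodesic $\vp(t)$. Let $u(t)$ be the geodesic on $Y_\sigma$ between the reductions of its end points. By the minimum principle $\vp(t)^y$ is a subgeodesic, so $\vp(t)^y\le\chi_y+\pi_\sigma^*u(t)$. The right side is $y$-homogeneous and competes in the envelope defining $\vp(t)$, so equality holds. Hence each $\bE_y$ is affine. The convexity of $\bL$ is the theorem of Berndtsson and P\u aun \cite{BP08}, applied on a resolution.
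\end{proof}

\subsection{Solitons as minimizers}
Put $\mathcal Y=\coprod_\sigma\sigma\times Y_\sigma$. For a.e.\ $x$, set $\Pi_\vp(x)=(y,\pi_y(x))$ with $y=\mm_\vp(x)$. Then \eqref{eq-nu} says that $\mu=\mu_\vp$ satisfies
\begin{equation}\label{eq-law}
(\Pi_\vp)_*\mu=\int_P\delta_y\otimes\MA(\vp^y)\,d\nu(y).
\end{equation}
By Legendre duality, for a.e.\ $x$ the function $y\mapsto\vp^y(x)$ is upper semicontinuous on $P$, and
\begin{equation}\label{eq-max}
\vp^y(x)\le\vp(x),\quad\text{with equality exactly for }y=\mm_\vp(x).
\end{equation}
Suppose that $\vp\in\cE^1_{\nu,T}$ and that an absolutely continuous measure $\mu$ satisfies \eqref{eq-law}. For $\vp'\in\Psh_T$ with $\vp'\ge\vp-C$, \eqref{eq-E} and \eqref{eq-max} give
\begin{equation}\label{eq-super}
\bE_\nu(\vp')-\bE_\nu(\vp)\le\int_X\big(\vp'^{\,y}-\vp^y\big)(x)\Big|_{y=\mm_\vp(x)}d\mu(x)\le\int_X(\vp'-\vp)\,d\mu .
\end{equation}

\begin{proposition}\label{prop-min}
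If $\vp$ minimizes $\bD$ on $\cE^1_{\nu,K}$ and $\bL(\vp)=0$, then $\vp$ is a $\nu$-soliton. Conversely, every $\nu$-soliton minimizes $\bD$ on $\cE^1_{\nu,T}$.
\end{proposition}
\begin{proof}
Let $f\ge0$ be a continuous $K$-invariant function with compact support in one piece $\sigma\times Y_\sigma$, extended by zero to $\mathcal Y$. For $s>0$ put
\[
\vp_s=\Big(\sup_{y\in P}\big[\chi_y+\pi_y^*\,\mathrm{env}(u^y+sf(y,\cdot))\big]\Big)^*\in\Psh_K .
\]
Then $\vp\le\vp_s\le\sup_y[\vp^y+sf(y,\pi_y)]$ almost everywhere. For general $x$, the function $y\mapsto f(y,\pi_y(x))$ is upper semicontinuous on $P$. So \eqref{eq-max} gives $\limsup(\vp_s-\vp)/s\le f\circ\Pi_\vp$ a.e.\ along $s=1/j$. By Jensen's inequality and Fatou's lemma,
\[
\limsup\frac{\bL(\vp_s)-\bL(\vp)}s\le\int f\circ\Pi_\vp\,d\mu_\vp .
\]
On the other hand, $\vp_s^y\ge\chi_y+\pi_y^*\,\mathrm{env}(u^y+sf(y,\cdot))$. By \eqref{eq-E} and Fatou's lemma,
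\[
\liminf\frac{\bE_\nu(\vp_s)-\bE_\nu(\vp)}s\ge\int_P\int f(y,\cdot)\,\MA(\vp^y)\,d\nu(y).
\]
Both sides of \eqref{eq-law}, with $\mu=\mu_\vp$, are $K$-invariant probability measures. By minimality the left one dominates the right one, so they are equal.

Now let $\vp$ be a soliton, let $\vp'$ be bounded, and let $\vp(t)$, $0\le t\le1$, be the geodesic joining them. Then $\vp(t)\ge\vp-Ct$. As $t\downarrow0$, the quotients $h_t=(\vp(t)-\vp)/t$ decrease to some $h\ge-C$. They are bounded above by $\vp'-\vp$, which lies in $L^1(\mu_\vp)$ by openness. Proposition \ref{prop-E}, dominated convergence and \eqref{eq-super} give
\[
\bL(\vp')-\bL(\vp)\ge\int h\,d\mu_\vp=\lim_{t\to0}\int h_t\,d\mu_\vp\ge\bE_\nu(\vp')-\bE_\nu(\vp).
\]
The case of a general $\vp'$ follows by decreasing approximation.
\end{proof}

\begin{proposition}\label{prop-g}
Let $\nu=g\,\DHM$ with $g$ smooth and positive. Then the $\nu$-solitons are the finite energy solutions of $\MA_g(\vp)=\mu_\vp$, where $\MA_g(\vp)=g(\mm_\vp)(\ddc\vp)^n/L^n$.
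\end{proposition}
\begin{proof}
Let $\vp$ be smooth with K\"ahler curvature. Where $T_\C$ acts freely, write $\vp=\vp(z,\xi)$, with $z$ a coordinate on the quotient and $\xi\in N_T$. The determinant of the complex Hessian is
\[
\det(\vp_{\xi\xi})\cdot\det\big(\vp_{z\bar z}-\vp_{z\xi}\vp_{\xi\xi}^{-1}\vp_{\xi\bar z}\big).
\]
The first factor is the Jacobian of $\xi\mapsto y=\vp_\xi$, and the second is $\det(\vp^y)_{z\bar z}$. Hence $\mu=\MA_g(\vp)$ satisfies \eqref{eq-law}, and so also \eqref{eq-super}. Along an affine path of such metrics $\MA_g$ varies continuously, so it is the derivative of $\bE_\nu$. Thus $\bE_\nu$ agrees with the energy $\bE_g$ of \cite{BW14,HL23} on smooth metrics. By decreasing approximation \cite{CGZ13} they agree on $\Psh_T$. The finite energy solutions are the normalized minimizers of $\bL-\bE_g$ \cite[Lemma 3.1]{HL23}, so Proposition \ref{prop-min} finishes the proof.
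\end{proof}

\section{Non-Archimedean invariants and slope formulas}\label{sec-NA}

\subsection{Valuations}\label{sec-val}
All valuations below satisfy $A(v)<\infty$. Let $\chi$ be a psh metric on a $\Q$-line bundle $M$. For divisorial $v$, let $v(\chi)$ be the generic Lelong number, normalized by $v(\log|f|^2)=v(f)$. We set $v(-\infty)=+\infty$.

Fix an equivariant resolution $Z\to X$ with a volume form $dV$, and put
\[
W_m(\chi)=\Big\{e\in H^0(X,mM+m_0L):\ \int_Z|e|^2e^{-m\chi-m_0\vp_0}dV<\infty\Big\}.
\]
The pullback of $L$ is big. By the uniform global generation of multiplier ideals, we can fix $m_0$ and a divisor $F\ge0$ on $Z$ so that the base ideal of $W_m(\chi)$ on $Z$ lies between $\mathcal J(m\chi)(-F)$ and $\mathcal J(m\chi)$. Let $v(W_m)$ be the least vanishing order of a section in $W_m$. Demailly's approximation theorem then gives
\begin{equation}\label{eq-Dem}
\big|v(\chi)-\tfrac1m\,v(W_m(\chi))\big|\le\tfrac Cm\,A(v).
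\end{equation}
This estimate extends the definition of $v(\chi)$ to all $v$, and remains valid for them (compare \cite[Appendix B]{BBJ21}). If $\chi$ is $K$-invariant, so is $W_m(\chi)$. Moreover $v(\chi)\le CA(v)$, uniformly for psh metrics on $L$.

If $v$ is quasi-monomial, perturbing its weights gives a divisorial $v'$ with
\begin{equation}\label{eq-sand}
v\le v'\le(1+\ep)v
\end{equation}
on the ideals of any prescribed birational model. So the following properties pass from divisorial to quasi-monomial valuations. The function $v(\cdot)$ is additive and decreasing. The condition $v(\chi)\ge c$ is preserved by regularized upper envelopes. Finally, let $v_\sigma$ be the restriction of $v$ to $\C(Y_\sigma)$, which is again quasi-monomial. Then
\begin{equation}\label{eq-pull}
v(\chi_y+\pi_\sigma^*u)=v(\chi_y)+v_\sigma(u).
\end{equation}
To see this for $v=\ord_E$, choose models on which $E$ dominates either $Y_\sigma$ or a divisor over $Y_\sigma$, and compute at a general point of $E$.

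For all $y\in\sigma$ we define
\[
\ell_y(v)=v(\chi_y),\qquad S_y(v)=\ell_y(v)+S_{L_y}(v_\sigma).
\]
Here $S_{L_y}$ is the expected vanishing order of \cite{BJ20}, so that
\[
S_{L_y}(\ord_E)=\frac1{\vol(L_y)}\int_0^\infty\vol(L_y-\lambda E)\,d\lambda .
\]
For rational $y$ these are the numbers described in the introduction. The product $\vol(L_y)S_{L_y}$ is homogeneous in $L_y$, and it increases when a semiample class is added. So if the barycentric coordinates of $y,y'\in\sigma$ agree up to factors $1\pm\ep$, then
\begin{equation}\label{eq-Scont}
S_{y'}(v)\le(1+C\ep)S_y(v)\quad\text{for all }v.
\end{equation}
We also have $0\le\ell_y(v)\le S_y(v)\le CA(v)$.

\subsection{Integrability}\label{sec-int}
Let $\chi$ be a psh metric on $-(K_X+D)$. The valuative criterion \cite[Theorem B.5]{BBJ21}, applied on $Z$, says that
\begin{equation}\label{eq-crit}
\int_Xe^{-\chi}<\infty\iff v(\chi)\le(1-\ep)A(v)\ \text{ for some $\ep>0$ and all $v$}.
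\end{equation}
In particular $A_\Theta\ge\kappa A$ for some $\kappa\in(0,1]$. By \eqref{eq-Dem}, the pair $(X,D+\frac1m\dv(e))$ is log Fano for large $m$ and general $e\in W_m(\psi)$. Hence $H^1(X,\mathcal O_X)=0$, and $\Aut^0(X)$ is a closed subgroup of $\mathrm{PGL}(R_m)$.

\begin{lemma}\label{lem-qm}
If $\vp\in\Psh_K$ and $\bL(\vp)=-\infty$, then $v(\vp)\ge A_\Theta(v)$ for some nontrivial $v\in\QM^K$.
\end{lemma}
\begin{proof}
Put $\chi=\vp+\psi$. The set $\{A\le1\}$ is compact in the Berkovich topology, since $A$ is lower semicontinuous \cite[Appendix A]{BoJ23}. By \eqref{eq-Dem}, $v\mapsto v(\chi)$ is continuous on this set. So \eqref{eq-crit} gives $v_0$ with $A(v_0)\le1\le v_0(\chi)$.

The valuation ideals $\mathfrak a_\bullet$ of $v_0$ have log canonical threshold at most $1$. By \cite[Theorem 1.1]{Xu20}, a finite threshold of a graded sequence of ideals on a klt pair is computed by a quasi-monomial valuation $w$. Scale it so that $w(\mathfrak a_\bullet)=1$. Then $A(w)\le1$, and $w\ge v_0$ on all ideals of $X$. By \eqref{eq-Dem}, $w(\chi)\ge1$.

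Extend $w$ trivially to $K_\C\times X$, and let $v$ be its image under the action map. Then $v\in\QM^K$, and $A(v)\le A(w)$ because that map is smooth. The valuations $v$ and $w$ agree on invariant ideals, so $v(\chi)=w(\chi)\ge1$.
\end{proof}

\subsection{Rays attached to valuations}
The Legendre transform of a subgeodesic ray $\vp(t)$, $t>0$, is $\hat\vp_\lambda=\inf_{t>0}(\vp(t)-\lambda t)$. It is psh or identically $-\infty$. It is concave and decreasing in $\lambda$, and $\vp(t)=\sup_\lambda(\hat\vp_\lambda+\lambda t)$. For $v\in\QM^K$ and bounded $\vp\in\Psh_K$, put
\[
P_\lambda\vp=\sup\{\chi\in\Psh_T:\ \chi\le\vp,\ v(\chi)\ge\lambda\},\qquad \cG_v^t\vp=\sup_\lambda\,(P_\lambda\vp+\lambda t).
\]
The family $P_\lambda\vp$ is $K$-invariant, and is concave, decreasing and left continuous in $\lambda$. It equals $\vp$ for $\lambda\le0$ and $-\infty$ for $\lambda>CA(v)$. By the Ross-Witt Nystr\"om correspondence (\cite{RW14}, \cite[Section 3]{DZ24}), $\cG_v^t\vp$ is a subgeodesic ray starting at $\vp$, with Legendre transform $P_\lambda\vp$. Its $t$-derivative lies in $[0,CA(v)]$.

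\begin{proposition}\label{prop-slope}
We have $\bE_\nu(\cG_v^t\vp)=\bE_\nu(\vp)+tS_\nu(v)$.
\end{proposition}
\begin{proof}
Fix $y\in\sigma$ and put $w=v_\sigma$. Infima commute, so the ray $(\cG^t_v\vp)^y$ has Legendre transform $(P_\lambda\vp)^y$. This is the largest $y$-homogeneous $\chi\le\vp$ with $v(\chi)\ge\lambda$. By Lemma \ref{lem-desc} and \eqref{eq-pull},
\[
(\cG_v^t\vp)^y=\chi_y+t\,\ell_y(v)+\pi_\sigma^*\,\cG_w^tu^y,
\]
where $\cG_w$ is the same construction on $(Y_\sigma,\theta_y)$. It remains to show that $E(\cG_w^tu)=E(u)+tS_{L_y}(w)$ for bounded $u$.

Replace $\cG^t_wu$ on $[0,t_1]$ by the geodesic with the same end points. The result is a subgeodesic ray from $u$, which lies above $\cG_w^tu$ and at bounded distance from it. Its Legendre transform therefore competes in the definition of $P_\lambda u$, and so the two rays coincide. Thus $\cG_w^tu$ is a geodesic ray. Its energy is affine in $t$, and the slope does not depend on the bounded function $u$.

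Take $u=0$ and $w=\ord_E$. By \cite[Theorem 3.9]{DZ24}, the slope is the integral over $\lambda>0$ of the non-pluripolar mass of $P_\lambda0$, divided by $\vol(L_y)$. After $\lambda[E]$ is removed, the current of $P_\lambda0$ has minimal singularities in the class $L_y-\lambda E$. So its mass is $\vol(L_y-\lambda E)$, and the slope is $S_{L_y}(w)$. The quasi-monomial case follows from \eqref{eq-sand}, and the case of trivial $w$ is clear.
\end{proof}

\subsection{Twists}
For $\xi\in N_K^\Theta$, the difference $\xi\cdot\psi-\psi$ is a constant. We normalize the action on metrics by
\[
\xi*\vp=\xi\cdot(\vp+\psi)-\psi,\qquad\text{so that}\qquad\bL(\xi*\vp)=\bL(\vp).
\]
For $v\in\QM^K$, the twist $v_\xi\in\QM^K$ is defined by $v_\xi(f)=v(f)+\la\alpha,\xi\ra$ on rational functions of weight $\alpha$. Fix $\xi\in N^\Theta_K$. For $\vp\in\Psh_K$ and $s\in\R$ put
\[
\vp^{(s)}=\inf_{t\in\R}\big((t\xi)*\vp-st\big),\qquad\text{so that}\qquad(t\xi)*\vp=\sup_s\,(\vp^{(s)}+st).
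\]

\begin{lemma}\label{lem-twist}
If $\vp^{(s)}\not\equiv-\infty$, then $A_\Theta(v_\xi)-v_\xi(\vp^{(s)})=A_\Theta(v)-v(\vp^{(s)})-s$.
\end{lemma}
\begin{proof}
Let $e$ be a rational section of $-m(K_X+D)$ of weight $\alpha$ for the canonical linearization. Then
\begin{equation}\label{eq-tw}
mA(v_\xi)-v_\xi(e)=mA(v)-v(e)-\la\alpha,\xi\ra .
\end{equation}
This formula of \cite{Li22} holds because $X$ is birationally a product with $K_\C$, and the Haar form of $K_\C$ has log discrepancy zero along toric valuations.

Let $e\in W_m(\vp^{(s)}+\psi)$ be a nonzero section of weight $\alpha$. Change variables by $\exp(\xi/2)$ in the integral defining $W_m$. The integral is unchanged. The integrand is multiplied by $e^{\la\alpha,\xi\ra-ms}$ and by a positive continuous function independent of $m$ and $e$. Hence $|\la\alpha,\xi\ra-ms|\le C$. Divide $e$ by a fixed weight vector of $R_{m_0}$, apply \eqref{eq-tw}, and minimize over $e$. Letting $m\to\infty$ in \eqref{eq-Dem} gives the claim.
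\end{proof}

\begin{lemma}\label{lem-prod}
Let $v=\wt_\xi$ with $\xi\in N_K^\Theta$. Then $\cG_v^t\vp=(t\xi)*\vp+tA_\Theta(v)$ for bounded $\vp\in\Psh_K$. Consequently $\bE_\nu(\xi*\vp)=\bE_\nu(\vp)-\beta(\wt_\xi)$ on $\Psh_K$, and $\xi\mapsto\beta(\wt_\xi)$ is linear on $N_K^\Theta$.
\end{lemma}
\begin{proof}
Let $\chi\in\Psh_K$. Lemma \ref{lem-twist} for the trivial valuation gives $v(\chi^{(s)})=A_\Theta(v)+s$ whenever $\chi^{(s)}\not\equiv-\infty$. Since $\chi=\sup_s\chi^{(s)}$, we have $v(\chi)\ge A_\Theta(v)+s$ exactly when $\chi^{(s')}\equiv-\infty$ for all $s'<s$. Hence $P_{A_\Theta(v)+s}\vp=\sup_{s'\ge s}\vp^{(s')}$, which is the first claim. The second follows from Proposition \ref{prop-slope} and decreasing approximation. It shows that the positively homogeneous function $\beta(\wt_\xi)$ is additive.
\end{proof}

\section{Existence and properness}\label{sec-exist}

\begin{definition}\label{def-coer}
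Put $\bJ_\nu(\vp)=\sup(\vp-\vp_0)-\bE_\nu(\vp)\ge0$. We say that $\bD$ is \emph{coercive modulo $N_K^\Theta$} if there are $\delta,C>0$ with
\[
\bD(\vp)\ge\delta\inf_{\xi\in N_K^\Theta}\bJ_\nu(\xi\cdot\vp)-C\qquad\text{for all }\vp\in\cE^1_{\nu,K}.
\]
\end{definition}

\begin{lemma}\label{lem-fin}
Suppose that $\bX$ is $\nu$-polystable and that $\vp\in\cE^1_{\nu,K}$. Then $v(\vp)<A_\Theta(v)$ for all nontrivial $v\in\QM^K$, and $\bL(\vp)>-\infty$.
\end{lemma}
\begin{proof}
For $\nu$-a.e.\ $y$, the function $u^y$ has finite energy, and hence zero Lelong numbers. By \eqref{eq-pull}, $v(\vp)\le v(\vp^y)=\ell_y(v)$. So $v(\vp)\le\ell_\nu(v)\le S_\nu(v)\le A_\Theta(v)$. By (P1) and (P2), one of the last two inequalities is strict. Now apply Lemma \ref{lem-qm}.
\end{proof}

\begin{lemma}\label{lem-cont}
Suppose that $\bL$ is finite on $\cE^1_{\nu,K}$. Let $\vp_j\in\Psh_K$ converge to $\vp$ in $L^1$, with $\vp_j\le\vp_0$ and $\bE_\nu(\vp_j)\ge-C$. Then $\bL(\vp_j)\to\bL(\vp)>-\infty$.
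\end{lemma}
\begin{proof}
It suffices to bound $e^{\vp_0-\vp_j}$ in $L^p(\mu_0)$ along a subsequence, for some $p>1$. Choose points $y_1,y_2,\dots$ of $P$ with two properties:
\begin{enumerate}
\item for each cell $\sigma$, the $y_i$ that lie in $\sigma$ are dense in the support of $\nu|_\sigma$;
\item $\liminf_j\sum_{i\le N}|\bE_{y_i}(\vp_j)|<\infty$ for each $N$.
\end{enumerate}
Almost every sequence for the product measure $\nu^{\otimes\mathbb N}$ has both properties, the second by Fatou's lemma.

Let $\chi=(\sup_i\chi_{y_i})^*$. By (1), $\chi\ge\chi_y$ for $\nu$-a.e.\ $y$. So $\chi\in\cE^1_{\nu,K}$ by Lemma \ref{lem-desc}, and $\bL(\chi)$ is finite. By openness there are $N$ and $p'>1$ such that $\chi'=\max_{i\le N}\chi_{y_i}$ satisfies $e^{\vp_0-\chi'}\in L^{p'}(\mu_0)$. The reductions $u_j^{y_i}$ of $\vp_j$ are uniformly bounded above, so
\[
\vp_j\ge\max_{i\le N}\vp_j^{y_i}\ge\chi'+\sum_{i\le N}\pi_{y_i}^*u_j^{y_i}-C'.
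\]
By (2), after passing to a subsequence, the $u_j^{y_i}$ with $i\le N$ have bounded energy and converge in $L^1$ to functions of finite energy. Pull them back to a resolution of $X$ on which the maps $\pi_{y_i}$ are regular. By \eqref{eq-pull}, the limits have zero Lelong number at every point. The uniform Skoda theorem \cite{Zer01} then bounds $\exp(-\pi_{y_i}^*u_j^{y_i})$ in $L^q$ for every $q<\infty$. Since $\mu_0$ has an $L^{1+\ep}$ density, H\"older's inequality gives the required bound.
\end{proof}

\begin{theorem}\label{thm-exist}
In Theorem \ref{thm-A}, \textup{(iii)} implies \textup{(ii)}, and \textup{(ii)} implies \textup{(i)}.
\end{theorem}
\begin{proof}
Under either hypothesis $\bL$ is finite on $\cE^1_{\nu,K}$. Also the linear function $\beta(\wt_\xi)$ of Lemma \ref{lem-prod} is bounded below, hence zero. So both $\bL$ and $\bE_\nu$ are invariant under $*$. Let
\[
\mathcal C=\big\{\vp\in\Psh_K:\ \sup(\vp-\vp_0)=0,\ \ \sup(\xi*\vp-\vp_0)\ge-1\ \text{ for all }\xi\in N_K^\Theta\big\}.
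\]
This set is compact in $L^1$. Since $\sup(\xi*\vp-\vp_0)\ge\bE_\nu(\vp)$, every $\vp\in\cE^1_{\nu,K}$ can be moved into $\mathcal C$ by the action and a constant. On $\mathcal C$ we have
\[
-\bE_\nu(\vp)-1\le\inf_\xi\bJ_\nu(\xi\cdot\vp)\le-\bE_\nu(\vp).
\]

Assume (ii). A minimizing sequence in $\mathcal C$ has bounded energy. By Proposition \ref{prop-E} and Lemma \ref{lem-cont}, any limit point is a minimizer. After normalization it is a soliton, by Proposition \ref{prop-min}.

Now assume (iii), and suppose that (ii) fails.

\medskip
\noindent\textbf{Step 1: a destabilizing ray.}
The coercivity inequality passes to decreasing limits, so it fails on bounded metrics. Thus there are bounded $\vp_j\in\mathcal C$ with
\[
\bL(\vp_j)\le-(1-1/j)\,T_j-j,\qquad T_j=-\bE_\nu(\vp_j).
\]
Lemma \ref{lem-cont} forces $T_j\to\infty$. Let $\vp_j(t)$, $0\le t\le T_j$, be the geodesic from $\vp_0$ to $\vp_j$. We have $\vp_j\le\vp_j(t)\le\vp_0$. So $\vp_j(t)\in\mathcal C$, and by convexity $\vp_j(t)$ decreases in $t$. Proposition \ref{prop-E} gives $\bE_\nu(\vp_j(t))=-t$ and $\bL(\vp_j(t))\le-(1-1/j)t$.

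A subsequence converges in $L^1_{\rm loc}$ to a decreasing subgeodesic ray $\vp(t)$, with $\vp_j(t)\to\vp(t)$ in $L^1$ for a.e.\ $t$. By Proposition \ref{prop-E} and Lemma \ref{lem-cont},
\begin{equation}\label{eq-ray}
\vp(t)\in\mathcal C,\qquad\bE_\nu(\vp(t))\ge-t,\qquad\bL(\vp(t))\le-t
\end{equation}
for a.e.\ $t$. By monotonicity this holds for all $t>0$.

\medskip
\noindent\textbf{Step 2: a valuation.}
The ray decreases to some $\vp_\infty\in\mathcal C$, and $\hat\vp_\lambda\ge\vp_\infty$ for $\lambda\le0$. Since $\bL(\vp(t))\ge\bL(\hat\vp_\lambda)+\lambda t$, we have $\bL(\hat\vp_\lambda)=-\infty$ for $\lambda>-1$. By concavity $\hat\vp_{-1+s}\ge(1-s)\hat\vp_{-1}+s\vp_\infty$ for $0<s<1$. So \eqref{eq-crit} shows that $\bL(\hat\vp_{-1})=-\infty$ as well. Lemma \ref{lem-qm} gives a nontrivial $v\in\QM^K$ with $v(\hat\vp_{-1})\ge A_\Theta(v)$.

The function $\lambda\mapsto v(\hat\vp_\lambda)$ is convex and increasing, and it is finite for $\lambda\le0$. Let $c\ge0$ be a subgradient at $-1$. If $c=0$, then $v(\hat\vp_\lambda)\ge A_\Theta(v)$ for all $\lambda$. This gives $v(\vp(t))\ge A_\Theta(v)$, contrary to Lemma \ref{lem-fin}. So $c>0$, and after replacing $v$ by $v/c$ we have
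\[
v(\hat\vp_\lambda)\ge\lambda+1+A_\Theta(v)\qquad\text{for all }\lambda.
\]
Since $\hat\vp_\lambda\le\vp_0$, this means that
\begin{equation}\label{eq-dom}
\vp(t)\le\cG_v^t\vp_0-(1+A_\Theta(v))\,t .
\end{equation}

\medskip
\noindent\textbf{Step 3: the contradiction.}
Apply $\bE_\nu$ to \eqref{eq-dom}. By \eqref{eq-ray} and Proposition \ref{prop-slope}, $\beta(v)\le0$. By (P1), $v=\wt_\xi$ with $\xi\in N_K^\Theta$. Lemma \ref{lem-prod} turns \eqref{eq-dom} into $(-t\xi)*\vp(t)\le\vp_0-t$. For $t>1$ this contradicts $\vp(t)\in\mathcal C$.
\end{proof}

\section{Yau-Tian-Donaldson conjecture for $\nu$-solitons}\label{sec-YTD}

We complete the proof of Theorem \ref{thm-A}, using Theorem \ref{thm-eq} of the Appendix.

\begin{proof}[Proof that \textup{(i)} implies \textup{(iii)}]
Let $\vp$ be a soliton. The stabilizer of $\mu_\vp$ in $H$ is compact (Lemma \ref{lem-cpt}). Let $K'\supset T$ be a maximal torus of it. Then $\vp\in\Psh_{K'}$. Maximal compact tori of the connected Lie group $H$ are conjugate. So, after moving $\vp$ by an element of $H$, we may assume that $K'\subset K$.

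Let $v\in\QM^{K'}$ be nontrivial. Let $\vp(t)$ be the decreasing limit of the rays $\cG_v^t\max(\vp,\vp_0-j)$. It is a subgeodesic ray from $\vp$, uniformly Lipschitz in $t$, with
\[
v(\hat\vp_\lambda)\ge\lambda,\qquad\bE_\nu(\vp(t))=\bE_\nu(\vp)+tS_\nu(v).
\]
Let $\lambda$ be smaller than the slope at infinity of the convex function $\bL(\vp(t))$. The Lipschitz bound gives $e^{-\hat\vp_\lambda}\le C\sum_{j\ge0}e^{\lambda j-\vp(j)}$, so $\bL(\hat\vp_\lambda)$ is finite. By \eqref{eq-crit}, $\lambda\le v(\hat\vp_\lambda)\le A_\Theta(v)$. So the slope is at most $A_\Theta(v)$. Since $\vp$ minimizes $\bD$, we get
\begin{equation}\label{eq-two}
tS_\nu(v)\le\bL(\vp(t))\le tA_\Theta(v).
\end{equation}
In particular $\beta(v)\ge0$.

Suppose that $\beta(v)=0$. By \eqref{eq-two}, Theorem \ref{thm-eq} applies to $\vp(t)-tA_\Theta(v)$. The resulting field $V$ commutes with $K'$, and the flow of $\mathrm{Im}\,V$ preserves $D$, $\Theta$ and $\mu_\vp$. By maximality this flow lies in $K'$. Hence
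\[
\vp(t)=(t\xi)*\vp+tA_\Theta(v)\qquad\text{for some }\xi\in N_{K'}^\Theta .
\]
It follows that $\vp^{(s)}\le\hat\vp_{A_\Theta(v)+s}$, so $v(\vp^{(s)})\ge A_\Theta(v)+s$. Put $v'=v_{-\xi}$. By Lemma \ref{lem-twist}, $v'(\vp^{(s)})\ge A_\Theta(v')$ for all $s$, and therefore $v'(\vp)\ge A_\Theta(v')$. Since $\mu_\vp$ is finite, \eqref{eq-crit} forces $v'$ to be trivial. Thus $v=\wt_\xi$. As $\QM^K\subset\QM^{K'}$ and $N_{K'}^\Theta\subset N_K^\Theta$, this proves (P1).

For (P2), let $v=\wt_\xi$ with $0\ne\xi\in N_K^\Theta$. Then $\beta(v)=0$, by (P1) and Lemma \ref{lem-prod}. The set $Q=\{y:\ell_y(v)\ge\ell_\nu(v)\}$ has full $\nu$-measure. By \eqref{eq-nu} and \eqref{eq-max}, $\vp=\sup_{y\in Q}\vp^y$ almost everywhere. By \eqref{eq-pull} and \eqref{eq-crit},
\[
\ell_\nu(v)\le v(\vp)<A_\Theta(v)=S_\nu(v).\qedhere
\]
\end{proof}

\begin{proof}[Proof of uniqueness]
Two solitons $\vp,\vp'$ both minimize $\bD$ and have $\bL=0$, so they have the same energy. Along the geodesic $\vp(t)$ joining them, $\bL\le0$ by convexity and $\bL\ge0$ by minimality. So Theorem \ref{thm-eq} applies on $(0,1)$. We have $\vp(t)\le(1-t)\vp+t\vp'$, and all the measures have mass one. Hence $\mu_{\vp(t)}$ converges to $\mu_\vp$ as $t\to0$ and to $\mu_{\vp'}$ as $t\to1$. The flow therefore carries $\mu_\vp$ to $\mu_{\vp'}$. It preserves $D$ and $\Theta$, so it carries $\ddc\vp$ to $\ddc\vp'$.
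\end{proof}

\section{Stability via special test configurations}\label{sec-special}

\begin{lemma}\label{lem-big}
If $\nu$ is big, then $S_\nu(v)>0$ for every nontrivial $v\in\QM^K$. If moreover $\nu$ is not supported in a hyperplane, then $S_\nu(v)>\ell_\nu(v)$.
\end{lemma}
\begin{proof}
Suppose that $v$ is nontrivial on $\C(X)^T$. Then it is nontrivial on $\C(Y_y)$ whenever $\dim Y_y=n-r$, and $S_y(v)>\ell_y(v)$ for such $y$. Otherwise $v=\wt_\xi$ with $0\neq\xi\in N_T$, and $S_y(v)=\ell_y(v)=\la y,\xi\ra-\min_P\la\cdot,\xi\ra$.
\end{proof}

\subsection{Complements}
A \emph{complement} of a pair $(X',\Delta)$ is a $\Q$-divisor $\Sigma\ge\Delta$ such that $(X',\Sigma)$ is lc and $K_{X'}+\Sigma\sim_\Q0$. We quote two results of Liu, Xu and Zhuang.
\begin{enumerate}
\item[(L1)] \cite[Lemma 3.2]{LXZ22}. Let $(X',\Delta)$ be a projective pair with $X'$ of Fano type, and let $G\ge0$ be a $\Q$-Cartier $\Q$-divisor. There is $\ep_0>0$, depending only on the dimension and the coefficients of $\Delta$ and $G$, with the following property. If $(X',\Delta+(1-\ep_0)G)$ has a complement, then so does $(X',\Delta+G)$.
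\item[(L2)] \cite[Theorem 4.2]{LXZ22}. Let $(X,\Delta)$ be log Fano, and let $v$ be monomial on a log smooth model $(Z,E)$ of it. Suppose that $v$ is an lc place of a complement $\Sigma$. Suppose also that the strict transform of $\Sigma-\Delta$ dominates an effective ample $\Q$-divisor that contains no stratum of $E$. Then the graded ring of $v$ on the section ring of $-(K_X+\Delta)$ is finitely generated, and the induced degeneration is klt.
\end{enumerate}
Say that $v$ \emph{absorbs} an effective divisor $G$ if $v$ is an lc place of a complement $\Sigma\ge D+\alpha G$ on $X$, for some $\alpha>0$. By averaging complements, this property is preserved by finite sums of divisors.

We will use the following observation twice.
\begin{enumerate}
\item[($*$)] Let $\rho:Z\to X$ be a resolution, and let $(Z,\Xi)$ be a sub-lc pair with $\rho_*\Xi\ge D$ and $-(K_Z+\Xi)$ ample. If $G'\ge0$ contains no lc center of $(Z,\Xi)$, then every lc place of $(Z,\Xi)$ absorbs $\rho_*G'$.
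\end{enumerate}
Indeed, add $\ep G'$ to $\Xi$, then add a general $\Q$-divisor in the ample class $-(K_Z+\Xi+\ep G')$, and push forward.

\begin{lemma}\label{lem-abs}
If $v\in\QM^K$ absorbs every $K$-invariant prime divisor of $X$, then $v$ is special.
\end{lemma}
\begin{proof}
We first show that $v$ absorbs a non-invariant prime divisor $G$. Take a nonzero $e\in R_m$ vanishing on $G$, and consider the linear system spanned by the $K$-translates of $e$. Choose an equivariant log resolution $\rho:Z\to X$ of this system and of $(X,D)$, on which $v$ is monomial along an invariant snc divisor $E=\sum E_i$. Let $G'$ be the moving part of $\rho^*\dv(e)$. Then $\rho_*G'\ge G$. The translates of $G'$ have no common point, so $G'$ contains no invariant subvariety.

Choose an invariant very ample divisor $G_0$ on $Z$ that does not contain the center of $v$. Choose a complement $\Sigma\ge D+\alpha\rho_*G_0$ with lc place $v$. Let $\Sigma_Z$ and $D_Z$ be the crepant pullbacks, and put
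\[
\Xi=(1-s)(\Sigma_Z-\alpha G_0)+s\Big(D_Z+\sum A(E_i)E_i\Big).
\]
This pair is sub-lc and has $v$ as an lc place. Its lc centers are strata of $E$, so they are invariant. For small $s>0$ the class $-(K_Z+\Xi)$ is ample. By ($*$), $v$ absorbs $G$.

Next take an effective $G_1\sim_\Q kL+K_X+D$ with $k\gg0$, and a complement $\Sigma_1\ge D+\alpha G_1$ with lc place $v$. For small rational $t>0$, put
\[
\Delta=D+(1-t)(\Sigma_1-D)-tG_1 .
\]
This is an effective klt boundary, and $-(K_X+\Delta)\sim_\Q tkL$. Take a log smooth model of $(X,\Delta)$ on which $v$ is monomial, and let $G_2$ be the image in $X$ of a general very ample divisor on it. Let $\Sigma_2\ge D+\alpha' G_2$ be a complement with lc place $v$. Then $(1-t)\Sigma_1+t\Sigma_2\ge\Delta+t\alpha' G_2$, and (L2) applies.
\end{proof}

\subsection{Basis type divisors}
\begin{lemma}\label{lem-basis}
Let $v,v'\in\QM^K$ and $\ep>0$. There is an invariant effective $\Q$-divisor $\Gamma\sim_\Q L$ such that $w(\Gamma)\le S_\nu(w)+\ep A(w)$ for all $w\in\QM^K$, and $w(\Gamma)\ge S_\nu(w)-\ep$ for $w=v,v'$.
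\end{lemma}
\begin{proof}
Up to arbitrarily small mass, $\nu$ is carried by compact subsets of the cells. By \eqref{eq-Scont} and the bound $S_y\le CA$, there is a probability measure $\nu'=\sum c_i\delta_{y_i}$, with $c_i$ and $y_i$ rational, such that $|S_{\nu'}-S_\nu|/A$ is uniformly as small as we like.

Each $R_{m,my_i}$ has a basis of $K$-weight vectors compatible with the filtrations of both $v$ and $v'$ \cite[Lemma 3.1]{AZ22}. Let $\Gamma_i$ be $\frac1m$ times the average of the divisors of this basis. As $m\to\infty$, we have $w(\Gamma_i)\to S_{y_i}(w)$ for $w=v,v'$. The uniform estimate $S_m\le(1+o(1))S$ of \cite[Corollary 3.6]{BJ20}, applied on a resolution of $Y_{y_i}$, gives $w(\Gamma_i)\le(1+o(1))S_{y_i}(w)$ uniformly in $w$. Take $\Gamma=\sum c_i\Gamma_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-B}]
Given $v,v'$ and a small rational $\eta>0$, choose $\ep<\kappa\eta/2$ and take $\Gamma$ from Lemma \ref{lem-basis}. Choose $m$ so large that $m_0/m\le\ep$ and that the error in \eqref{eq-Dem} for $\psi$ is at most $\ep A$. For $0\le c\le1-\eta$, the pair $(X,D+\frac1mW_m(\psi)+c\Gamma)$ is $K$-invariant, and its anti-log-canonical class $(1-c-m_0/m)L$ is ample. Its log discrepancy function $A_c$ satisfies
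\begin{equation}\label{eq-Ac}
\begin{gathered}
A_c(w)\ge c\beta(w)+(1-c)A_\Theta(w)-2\ep A(w)>c\beta(w),\\
A_{1-\eta}(v)\le\beta(v)+C_v\,\eta,
\end{gathered}
\end{equation}
for all nontrivial $w\in\QM^K$.

\medskip
\noindent\textbf{Step 1: if $\beta(v)<0$ for some $v$, then $\beta<0$ at a special divisorial valuation.}
This is a tie-breaking argument, as in \cite{Zhu21}. For small $\eta$, \eqref{eq-Ac} shows that the pair is lc but not klt for some $c\in(0,1-\eta)$. It also shows that $\beta<0$ at the invariant lc places. Take an equivariant log resolution $\rho:Z\to X$ with invariant snc divisor $\sum E_i$, such that $\rho^*L-F$ is ample for some $F=\sum f_iE_i$ with general rational $f_i>0$. For general $e\in W_m(\psi)$ and small $\delta>0$, put
\[
\Xi=D_Z+\tfrac1m\rho^*\dv(e)+c'\rho^*\Gamma+\delta F,
\]
where $c'$ is maximal subject to $(Z,\Xi)$ being sub-lc. Then $-(K_Z+\Xi)$ is ample. Exactly one $E_i$ has coefficient one, and it is an lc place of the unperturbed pair. By ($*$), $\ord_{E_i}$ absorbs every prime divisor of $X$ other than $E_i$. If $E_i$ is a divisor on $X$, it has coefficient one in these complements and is absorbed too. By Lemma \ref{lem-abs}, $\ord_{E_i}$ is special.

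\medskip
\noindent\textbf{Step 2: if $\beta\ge0$ on $\QM^K$, then every nontrivial zero $v$ of $\beta$ is special.}
Let $G$ be an invariant prime divisor, and take $v'=\ord_G$. By Lemma \ref{lem-big} we can fix a rational $\alpha$ with $0<\alpha<S_\nu(v')$. By \eqref{eq-Ac}, the pair with $c=1-\eta$ is klt. Choose general members of $W_m(\psi)$ and of the remaining ample class. For small $\eta$ this gives klt complements $\Sigma_\eta\ge D+\alpha G$, with $A_{X,\Sigma_\eta}(v)\to0$ as $\eta\to0$.

Write $v=v_a$ in a cone of invariant monomial valuations $v_b$, $b\in\R^k_{>0}$, where the entries of $a$ are linearly independent over $\Q$. The functions $b\mapsto A_{X,\Sigma_\eta}(v_b)$ are convex and homogeneous, and they lie between $0$ and $A(v_b)$. So they are Lipschitz on a conical neighborhood of $a$, uniformly in $\eta$. By Kronecker's theorem, $a$ is a positive combination of integer vectors $b_i$ that are as close as we like to the ray $\R_{>0}a$. Let $E_i$ be the prime divisor corresponding to $v_{b_i}$. Choosing first the $b_i$ and then $\eta$, we get $A_{X,\Sigma_\eta}(E_i)<\ep_0$. Here $\ep_0<1$ is the constant of (L1) for the coefficients of $D+\alpha G$ and $1$.

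By \cite[Corollary 1.4.3]{BCHM10}, there is a $\Q$-factorial model $X'\to X$ that extracts exactly those $E_i$ which are exceptional. It is of Fano type, since the crepant pullback of $\Sigma_\eta$ is effective, klt and big. Let $\Delta'$ be the strict transform of $D+\alpha G$ with the $E_i$ removed. Then $(X',\Delta'+(1-\ep_0)\sum E_i)$ has a complement. By (L1), so does $(X',\Delta'+\sum E_i)$. Its pushforward is a complement $\Sigma\ge D+\alpha G$ that has every $E_i$ as an lc place. By convexity, $v$ is an lc place too. So $v$ absorbs $G$, and Lemma \ref{lem-abs} applies. Steps 1 and 2 prove the first statement.

\medskip
\noindent\textbf{Step 3: algebraic singularities.}
Suppose that (P1) holds on special divisorial valuations. By Step 1, $\beta\ge0$. Let $v=v_a$ be a nontrivial zero. By Step 2, $\gr_vR$ is generated by finitely many $K$-weight vectors $e_i$. The functions $v_b(e_i)$ and $v_b(\mathfrak b)$ are rationally piecewise linear in $b$, so they are linear on a ball around $a$.

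Apply Lemma \ref{lem-basis} with $v'=v$, using bases that consist of monomials in the $e_i$. Then $v_b(\Gamma)$ is linear on this fixed ball, for every $\ep$. For $b,b'$ in the ball with $b+b'=2a$, letting $\ep\to0$ gives $S_\nu(v_b)+S_\nu(v_{b'})\ge2S_\nu(v)$. Hence $\beta(v_b)+\beta(v_{b'})\le0$, and $\beta$ vanishes on the ball. For rational $b$, the valuation $v_b$ is divisorial, and it is special by Step 2. So $v_b=\wt_{\xi_b}$ with $\xi_b\in N_K^\Theta$. Letting $b\to a$ gives $v=\wt_\xi$ with $\xi\in N^\Theta_K$.
\end{proof}

\section{Examples}\label{sec-ex}

\subsection{Toric varieties}\label{sec-toric}
If $r=n$, the quotients are points. Metrics become convex functions on $\R^n$, and \eqref{eq-nu} reads $(\nabla\vp)_*(e^{-\vp-\psi}dx)=\nu$. Let $b$ be the barycenter of $\nu$, and let $Q$ be the closed convex hull of the image of $\nabla\psi$. Then
\[
\beta(\wt_\xi)=-\la b,\xi\ra-\min_Q\la\cdot,\xi\ra .
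\]
For $\psi=0$, polystability means that $b=0$ and that $\nu$ is not supported in a hyperplane. This is the theorem of \cite{CK15} for measures on $P$.

Now take $X=\PP^1\times\PP^1$, $D=0$, $L=B=\mathcal O(1,1)$, $P=[-\frac12,\frac12]^2$ and $\psi(x)=|x|/4$. Suppose that $|b|=1/4$ and that $b$ has irrational slope. Then $\beta(\wt_\xi)=|\xi|/4-\la b,\xi\ra$ is positive on all nontrivial invariant divisorial valuations. It vanishes at $\xi=b$, while $N_K^\Theta=0$. So there is no soliton.

\subsection{Coupled K\"ahler-Einstein metrics}
Let $Y$ be a Fano manifold with $-K_Y=L_0+\dots+L_r$, where the $L_i$ are ample $\Q$-line bundles. Let $X=\PP(\bigoplus kL_i)$ for a divisible $k$, with homogeneous fibre coordinates $z_i$. Put $D=(1-\frac1k)\sum\{z_i=0\}$ and $\Theta=0$. Then $L=\frac{r+1}k\mathcal O(1)$, the polytope $P$ is a simplex, and the reduction at its $i$-th vertex is $(Y,(r+1)L_i)$. Let $\nu$ be the uniform measure on the vertices. It is big. By \eqref{eq-max}, a soliton has the form
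\[
\vp=(r+1)\max_ix_i,\qquad x_i=\phi_i+\tfrac1k\log|z_i|^2,
\]
with $\phi_i$ a psh metric on $L_i$. Along the fibres, $\mu_\vp$ is $e^{-\sum\phi_j}\exp(\sum x_j-(r+1)\max x_j)$ times Haar measure. Each region $\{x_i=\max_jx_j\}$ therefore contributes the same constant multiple of $e^{-\sum\phi_j}$. So \eqref{eq-nu} becomes
\[
\MA(\phi_0)=\dots=\MA(\phi_r)=c\,e^{-\phi_0-\dots-\phi_r}.
\]
This is the system of \cite{HW19}, for which a uniform stability criterion was obtained in \cite{FH24}.

\subsection{The plane with a conic}
Let $X=\PP^2$ and $\Theta=0$. Let $D=c\,\{z_0z_2=z_1^2\}$ with $c\in(0,1)$ rational, and let $T=K=S^1$ act with weights $(-1,0,1)$. Then $P=[-d,d]$ with $d=3-2c$. For $y\ge0$, the space $R_{m,my}$ consists of $z_2^{my}$ times the binary forms of degree $m(d-y)/2$ in $z_0z_2$ and $z_1^2$. The case $y\le0$ is symmetric.

Condition (P1) forces $\int y\,d\nu=0$, and then $\beta$ is invariant under twists by \eqref{eq-tw}. So it remains to test the invariant curves. Put $M=\int|y|\,d\nu$. The values of $\beta$ on the given conic, on $\{z_1=0\}$, on $\{z_0=0\}$ and on the other smooth invariant conics are
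\[
\frac{1-2c+M}4,\qquad\frac{2c-1+M}2,\qquad\frac{1+2c-M}4,\qquad\frac{1+2c+M}4 .
\]
Hence, for an arbitrary probability measure $\nu$ on $[-d,d]$, a $\nu$-soliton exists if and only if
\[
\int y\,d\nu=0\qquad\text{and}\qquad|1-2c|<\int|y|\,d\nu<1+2c .
\]
For $\nu=\DHM$ we have $M=d/3$, and we recover the known K\"ahler-Einstein range $c<3/4$.

\section{Appendix: The equality case of Berndtsson's convexity on klt pairs}

As in \cite{Ber15,LSWZ26}, we obtain a vector field from a weighted divergence equation, and we use openness for domination. We regularize on a Stein exhaustion, which avoids any loss of positivity. Put $\omega=\ddc\vp_0$.

\begin{lemma}\label{lem-cpt}
Let $\mu=\mu_\vp$ be finite. Its stabilizer in $\Aut^0(X)$ is compact. If a holomorphic vector field $V$ satisfies $\int V(a)\,d\mu=0$ for all smooth functions $a$, then $V=0$.
\end{lemma}
\begin{proof}
The stabilizer is closed in $\mathrm{PGL}(R_m)$. A divergent sequence in it would, after rescaling, subconverge to a nonzero singular matrix. Then $\mu$ would be carried by a proper linear subspace, which is impossible. In the second statement, both $\mathrm{Re}\,V$ and $\mathrm{Im}\,V$ preserve $\mu$. A compact subgroup of $\mathrm{PGL}(R_m)$ contains no nontrivial complex one-parameter subgroup, so $V=0$.
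\end{proof}

\begin{theorem}\label{thm-eq}
Let $\vp(t)$ be a subgeodesic on an open interval, such that each $\mu_t=\mu_{\vp(t)}$ is a probability measure. Then there is a holomorphic vector field $V$ on $X$ with $\iota_V[D]=\iota_V\Theta=0$ and the following properties. The flow of $\mathrm{Im}\,V$ preserves each $\mu_t$. The time $s$ flow of $-\mathrm{Re}\,V$ carries $\mu_t$ to $\mu_{t+s}$. Every automorphism that preserves all $\mu_t$ preserves $V$.
\end{theorem}
\begin{proof}
Let $U\subset X^{\rm reg}\setminus D$ be an affine open set on which $K_X$ and $L$ are trivial. Since $D\ge0$ and psh metrics are bounded above, $\mu_t\ge c\,\omega^n$ for some $c>0$.

\medskip
\noindent\textbf{Step 1: a Poincar\'e inequality.}
For $\mu=\mu_t$ and $h\in L^2(U,\mu)$, we claim that
\begin{equation}\label{eq-Poin}
\inf_{z\in\C}\|h-z\|_{L^2(\mu)}\le C\|\db h\|_{L^2(\mu,\omega)} .
\end{equation}
This is a version of \cite[Lemma 6.3]{Ber15}. Cover $X$ by finitely many open sets $\Omega_i\Subset\Omega_i'$, with $\Omega'_i$ Stein and $\omega$ having a bounded potential on it. H\"ormander's estimate \cite{Dem82} on the Stein manifold $U\cap\Omega_i'$ gives holomorphic $h_i$ with $\|h-h_i\|\le C\|\db h\|$ there. Since $\mu\ge c\,\omega^n$ and $X$ is normal, $h_i$ extends to $\Omega_i'$, and the cocycle $h_i-h_j$ is $O(\|\db h\|)$ on compact sets. The \v Cech coboundary has closed range, and its kernel consists of the constants. By the open mapping theorem, there is a constant $z$ with $\sup_{\Omega_i}|h_i-z|\le C\|\db h\|$ for all $i$. This proves \eqref{eq-Poin}.

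\medskip
\noindent\textbf{Step 2: regularization.}
Work near a fixed $t_0$, and put $q=\vp_0-\vp(t_0)+C\ge1$. By convexity in $t$, $|\dot\vp(t)|\le Cq$ near $t_0$. After shrinking the interval, $\mu_t\le e^{\delta q}\mu_{t_0}$ with $\delta$ as small as we like. By openness, $q^2e^{\delta q}\mu_{t_0}$ is then finite. This justifies the uses of dominated convergence below.

Exhaust $U$ by Stein open sets $U_k\Subset U_{k+1}$. Using an embedding of $U$ in $\C^N$, a holomorphic retraction and convolution, we find smooth subgeodesics $\vp_k(t)\downarrow\vp(t)$ and smooth psh functions $\psi_k\downarrow\psi$, defined near $\overline U_k$. We can keep $\vp_k(t)\le\vp_0+C$ on $U_k$, so that $|\dot\vp_k|\le Cq$. Let $\mu_{k,t}=e^{-\vp_k(t)-\psi_k}$ on $U_k$, and let $I_k(t)$ be its mass. Then $I_k\uparrow1$, so $I_k''\to0$ as distributions. Moreover
\[
-I_k''=\int(\ddot\vp_k-\dot\vp_k^2)\,d\mu_{k,t}\ge-C .
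\]
By Fatou's lemma, $\liminf_k(-I_k''(t))\le0$ for a.e.\ $t$.

Fix such a $t$, and pass to a subsequence that realizes the lower limit. By convexity and Fubini's theorem, we may also assume that $f_k=\dot\vp_k(t)$ converges a.e.\ to $f=\dot\vp(t)$. Write $\mu=\mu_t$ and $\mu_k=\mu_{k,t}$. Differentiating the total mass gives $\int f\,d\mu=0$.

\medskip
\noindent\textbf{Step 3: a vector field on almost every slice.}
Choose complete K\"ahler metrics $\omega_k\ge\omega$ on $U_k$ that converge locally uniformly to $\omega$. Let $\Box_k=\db^*\db$ on $L^2(U_k,\mu_k,\omega_k)$. For $\ep>0$, solve $h_k+\ep^{-1}\Box_kh_k=f_k$. Let $V_k$ be the $(1,0)$-vector field dual to $\ep^{-1}\db h_k$. For $a$ smooth near $\overline U_k$ we have
\begin{equation}\label{eq-div}
\int V_k(a)\,d\mu_k=\int(f_k-h_k)\,a\,d\mu_k,\qquad\|h_k\|^2+\ep\|V_k\|^2=\la f_k,h_k\ra .
\end{equation}
Put $\Phi=\vp_k+\psi_k$. The Bochner-Kodaira inequality on a complete manifold gives
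\[
\|\db V_k\|^2+\int\Phi_{i\bar j}V_k^i\overline{V_k^j}\,d\mu_k\le\|f_k-h_k\|^2 .
\]
Plurisubharmonicity in the direction $\partial_\tau-V_k$ gives
\[
\ddot\vp_k-2\,\mathrm{Re}\,V_k(f_k)+\Phi_{i\bar j}V_k^i\overline{V_k^j}\ge0 .
\]
Integrate this, and use \eqref{eq-div} with $a=f_k$. Since $2\,\mathrm{Re}\la f_k-h_k,f_k\ra-\|f_k-h_k\|^2=\|f_k\|^2-\|h_k\|^2$, we obtain
\begin{equation}\label{eq-Boch}
\|\db V_k\|^2\le-I_k''(t)+\|h_k\|^2 .
\end{equation}

For fixed $\ep$, the norms $\|h_k\|$ and $\|V_k\|$ are bounded by \eqref{eq-div}. Along a subsequence, $h_k\sqrt{\mu_k}$ and $V_k\sqrt{\mu_k}$, extended by zero, converge weakly in $L^2$ to $h\sqrt\mu$ and $V^\ep\sqrt\mu$. Here $V^\ep$ is $\omega$-dual to $\ep^{-1}\db h$. Also $f_k\sqrt{\mu_k}\to f\sqrt\mu$ strongly. By \eqref{eq-div}, \eqref{eq-Poin} and $\int f\,d\mu=0$,
\[
\limsup_k\|h_k\|^2+\ep\|V^\ep\|^2\le\la f,h\ra\le C\ep\|V^\ep\| .
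\]
Hence $\|V^\ep\|\le C$ and $\limsup\|h_k\|^2\le C\ep$. By \eqref{eq-Boch}, $\|\db V^\ep\|^2\le C\ep$. Let $V_t$ be a weak limit of $V^\ep$ as $\ep\to0$. It is holomorphic and square integrable on $U$. So it extends to $X^{\rm reg}$, and then to $X$ by normality. By \eqref{eq-div},
\begin{equation}\label{eq-Vt}
\int V_t(a)\,d\mu_t=\int a\,\dot\vp(t)\,d\mu_t=-\frac d{dt}\int a\,d\mu_t\qquad\text{for all smooth $a$ on $X$}.
\end{equation}

\medskip
\noindent\textbf{Step 4: the field is constant.}
By Lemma \ref{lem-cpt}, \eqref{eq-Vt} determines $V_t$ in the finite dimensional space of holomorphic vector fields. So $V_t$ is measurable and locally bounded in $t$, and it is preserved by every automorphism that preserves all $\mu_t$. Take $a$ real in \eqref{eq-Vt}. The imaginary part shows that $\mathrm{Im}\,V_t$ preserves $\mu_t$. The real part shows that $\mu_t=(\gamma_t)_*\mu_{t_0}$, where $\gamma_t\in\Aut^0(X)$ is the flow of the time dependent field $-\mathrm{Re}\,V_t$, with $\gamma_{t_0}=1$.

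Let $G_0$ be the identity component of the stabilizer of $\mu_{t_0}$, with Lie algebra $\mathfrak g_0$. By the preceding paragraph $\gamma_t^{-1}\dot\gamma_t\in i\mathfrak g_0$. So $\gamma_t$ lies in the complexification $\exp(i\mathfrak g_0)G_0$. For $t_1>t_0$ there is therefore a holomorphic field $V$ with $\mathrm{Im}\,V\in\mathfrak g_0$, such that the flow of $-\mathrm{Re}\,V$ carries $\mu_{t_0}$ to $\mu_{t_1}$ in time $t_1-t_0$.

Let $F_\tau$ be the complex flow of $-V$, and write $F_\tau^*\mu_{t_0+\tau+\bar\tau}=e^{-\Psi(x,\tau)}$ in local coordinates on $X^{\rm reg}$. The function $\Psi$ is psh in $(x,\tau)$. For fixed $x$ it is bounded above on the strip $0\le\tau+\bar\tau\le t_1-t_0$, because $G_0$ is compact. It equals $\Psi(x,0)$ on both boundary lines. By the maximum principle $\Psi(x,\tau)\le\Psi(x,0)$. All the measures have mass one, so equality holds. Hence $V$ satisfies \eqref{eq-Vt} for a.e.\ $t\in[t_0,t_1]$, and $V_t=V$ is independent of $t$.

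Finally, $\ddc\Psi$ is annihilated by $\partial_\tau$. It is the sum of three positive currents, the pullbacks of $\ddc\vp$, $\Theta$ and $[D]$. So each of them is annihilated by $\partial_\tau$, which gives $\iota_V\Theta=\iota_V[D]=0$.
\end{proof}

\end{document}
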